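\documentclass[12pt,a4paper]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{proposition}[satz]{Proposition}
\newtheorem{bsp}[satz]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Pv}{\mathbb{P}}
\newcommand{\Qv}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\med}{med}

\begin{document}

\title{On the Rank of Random Matrices with Non-Identically Distributed Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the invertibility of a matrix with arbitrary independent entries is governed by Hall's marriage condition. Form the random bipartite graph of the entries that differ from their most likely values. If this graph is likely to keep a perfect matching after thinning by a factor $\exp(C(\ln\ln n)^3)$, then the matrix and each of its deterministic shifts are invertible with high probability. Up to this factor the condition is necessary. The proof rests on a dimension-free comparison inequality, which also applies to ranks and permanents and gives exponential bounds of the right order for band matrices and expanders.
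\end{abstract}

\section{Introduction and Notation}

Let $X=(X_{i,j})$ be an $m\times n$ matrix with independent complex entries. Riemer and Sch\"utt \cite{RS} estimated its largest singular value, up to a logarithmic factor, without assuming that the entries have a common distribution. For Gaussian entries the factor was removed by Lata\l a, van Handel and Youssef \cite{LHY}. We turn to the other end of the spectrum. There, in the same generality, the first question is whether the smallest singular value is different from zero or, more generally, what the rank is. We put
$$
p_{i,j}=1-\max_{a\in\C}\Pv(X_{i,j}=a)
$$
and denote by $G(p)$ the random bipartite graph on the rows and columns that contains the edges $(i,j)$ independently with probabilities $p_{i,j}$.

Two extreme situations are well understood. If every entry either is zero or has no atoms, then the rank is almost surely the size of a largest matching of nonzero entries \cite{Ed}. If $m=n$ and all $p_{i,j}$ are bounded away from zero, then $X$ is singular with exponentially small probability. For random signs this is the theorem of Kahn, Koml\'os and Szemer\'edi \cite{KKS}, which strengthened \cite{Ko} and was made sharp in \cite{Ti1}. Non-identical distributions are treated in \cite{BVW,LTV,HKS}.

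In both situations $X$ is invertible for the same reason, namely that $G(p)$ has a perfect matching. This suggests that cancellation among discrete entries never does much more harm than deleting edges at random. Statements of this kind are known for sparse homogeneous matrices \cite{CV,BR}. For structured matrices, earlier results restrict either the entries or the pattern. Rudelson and Zeitouni \cite{RZ} treat Gaussian entries on expanding patterns, and Cook \cite{Co} treats dense patterns. Tikhomirov \cite{Ti2} allows any pattern but assumes bounded densities, and he poses the removal of this assumption as a problem. The circular law of Han and Song \cite{HS} for general doubly stochastic profiles also rests on a continuity condition. Discrete band matrices are studied in \cite{JJLO,Ha1,Ha2}. In \cite{Ha1} invertibility is proved for certain integer entries and bandwidth $n^{\alpha}$, $\alpha>2/3$.

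Our main result has no hypothesis on the distributions or on the pattern. It covers two kinds of events $D$, each with an associated family $\cM$ of matchings.
\begin{itemize}
\item[(i)] $D=\{\rank X<r\}$, and $\cM$ consists of all matchings with $r$ edges.
\item[(ii)] $m=n$ and $D=\{P(X)=a\}$, where $a\in\C$ and
$$
P(X)=\sum_{\pi\in\cM}c_\pi\prod_{i=1}^nX_{i,\pi(i)} .
$$
Here $\cM$ is any set of permutations, viewed as perfect matchings, and the $c_\pi$ are nonzero. The determinant and the permanent are examples.
\end{itemize}

\begin{satz}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $D$ and $\cM$ be as in (i) or (ii), let $N\geq\max\{m,n,16\}$, and put
$$
L=\exp\left(C(\ln\ln N)^3\right).
$$
If $G(p/L)$ contains a member of $\cM$ with probability at least $\frac12$, then $\Pv(D)\leq\frac1N$.
\end{satz}

The numbers $p_{i,j}$ do not change when a deterministic matrix is added to $X$, so the theorem holds for every shift of $X$. In Section \ref{sec:lower} we observe that, apart from the factor $L$, no weaker hypothesis gives this conclusion.

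The theorem is derived from an inequality in which the dimension does not appear. Let $B$ be a random set of rows and $B'$ a random set of columns, each containing every index with probability $\theta$. Let $G_\theta(p)$ be the graph $G(\theta^4p/256)$ with all edges of $B\times B'$ removed. All these random choices are independent.

\begin{satz}\label{thm:compare}
Let $D$ and $\cM$ be as in (i) or (ii), and let $\theta\in\{\frac14,\frac15,\frac16,\dots\}$. Then
$$
\Pv(D)\leq\Pv\left(G_\theta(p)\text{ contains no member of }\cM\right).
$$
\end{satz}

For dense matrices this gives a short proof of the exponential bound of \cite{KKS}, and of the corresponding bound for the permanent due to Hunter, Kwan and Sauermann \cite{HKS}. For band matrices and expanders of degree $d\geq C\ln n$ it gives the bound $e^{-cd}$. Theorem \ref{thm:main} reaches, for instance, every regular pattern with edge connectivity at least $L^2$.

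The comparison of a row with a sparser row, and the Fourier argument behind Lemma \ref{lem:halasz}, are due to Hal\'asz \cite{Hal} and to Kahn, Koml\'os and Szemer\'edi; see also \cite{TV,BVW}. The closest earlier argument that we know is that of \cite{HKS}, which applies such a comparison to the permanent. We add two things. First, the gain in the comparison is spent on making most rows Gaussian, and the procedure is then repeated on the columns. Second, Lemma \ref{lem:spread} allows us to remove the block $B\times B'$ by means of the threshold theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}.

We do not know whether $L$ can be replaced by a constant. Our results concern the vanishing of singular values and give no lower bound on their size.

Throughout, $\e_j$ and $\e_{i,j}$ are uniform random signs and $g_j$ are standard Gaussian variables. A \emph{selector} of mean $\mu$ is a $\{0,1\}$-valued variable with expectation $\mu$. All these variables are independent. We write $\nu(G)$ for the size of a largest matching in $G$. If a matching $\sigma$ covers the column $j$, then $\sigma(j)$ is the row matched to $j$.

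\section{The upper estimate}

We fix $\theta$ as in Theorem \ref{thm:compare} and put
$$
\mu=\theta^2/8,\qquad \rho=\theta^2/32 .
$$
The first lemma is a form of Hal\'asz's inequality. Its proof uses Kneser's theorem \cite{Kn}: nonempty compact subsets $A,A'$ of a torus satisfy $|A+A'|\geq\min\{1,|A|+|A'|\}$, where $|\cdot|$ is the normalized Haar measure.

\begin{lem}\label{lem:halasz}
Let $v_1,\dots,v_K$ be nonzero vectors in a complex vector space, let $v$ be any vector, and let $\delta_j$ be selectors of mean $\mu$. Then
$$
\Pv\Big(\sum_{j=1}^K\e_jv_j=v\Big)\leq\theta\,\Pv\Big(\sum_{j=1}^K\delta_j\e_jv_j=0\Big)+(1-\theta)(1-\rho)^K .
$$
\end{lem}

\begin{proof}
For $K=0$ the right-hand side equals $1$. For $1\leq K\leq4/\theta^2$ the left-hand side is at most $\frac12$, while $(1-\theta)(1-\rho)^K\geq\frac34\cdot\frac78$. So let $K>4/\theta^2$.

The group generated by $v,v_1,\dots,v_K$ is torsion-free, and we identify it with $\mathbb Z^\ell$. On the torus $\mathbb R^\ell/\mathbb Z^\ell$ let
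$$
\psi(t)=\sum_{j=1}^K\sin^2(\pi\langle t,v_j\rangle),\qquad A_u=\{t:\psi(t)\leq u\}.
$$
We use Fourier inversion, the inequality $|\cos x|\leq e^{-(\sin^2x)/2}$, and the fact that $t\mapsto2t$ preserves the measure. This gives
$$
\Pv\Big(\sum_j\e_jv_j=v\Big)\leq\int\prod_j|\cos(2\pi\langle t,v_j\rangle)|\,dt\leq\int e^{-\psi/2}\,dt=\int_0^\infty e^{-u}|A_{2u}|\,du .
$$
Since $1-x\geq e^{-2x}$ for $0\leq x\leq\frac12$, we also have
\begin{align*}
\Pv\Big(\sum_j\delta_j\e_jv_j=0\Big)&=\int\prod_j\left(1-2\mu\sin^2(\pi\langle t,v_j\rangle)\right)dt\\
&\geq\int e^{-\theta^2\psi/2}\,dt=\int_0^\infty e^{-u}|A_{2u/\theta^2}|\,du .
\end{align*}
The function $\sqrt\psi$ is subadditive. Hence the sum of $1/\theta$ copies of $A_{2u}$ is contained in $A_{2u/\theta^2}$. The mean of $\psi$ is $K/2$, so the closed set $A_{2u/\theta^2}$ has measure less than $1$ when $u<K\theta^2/4$. For these $u$, Kneser's theorem yields $|A_{2u}|\leq\theta|A_{2u/\theta^2}|$. The remaining values of $u$ contribute at most
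$$
e^{-K\theta^2/4}\leq e^{-1/2}e^{-K\theta^2/8}\leq(1-\theta)(1-\rho)^K .\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:signs}
Let $X_{i,j}=a_{i,j}+\e_{i,j}b_{i,j}$ with deterministic $a_{i,j},b_{i,j}\in\C$, and let $\Gamma=\{(i,j):b_{i,j}\neq0\}$. Form $\Gamma'$ by keeping each edge of $\Gamma\setminus(B\times B')$ independently with probability $\mu\rho$. Then
$$
\Pv(D)\leq\Pv\left(\Gamma'\text{ contains no member of }\cM\right).
$$
\end{proposition}

\begin{proof}
Let $D_0=D$ in case (i) and $D_0=\{P=0\}$ in case (ii). Suppose that all rows except one, $y$, are fixed. Then $D_0$ is either impossible or of the form $\{y\in E\}$ with a linear subspace $E$. In case (ii) this holds because $P$ is linear in $y$. In case (i) it holds because $D_0$ depends on $y$ only when the other rows span a space of dimension $r-1$. The same is true for columns.

\emph{The rows.} Let $y$ be the $i$-th row of $X$. Define a new random vector $y'$ by
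$$
y'=\begin{cases}\sum_j\delta_j\e_jb_{i,j}e_j&\text{if }i\in B,\\[1mm]
\sum_j\delta_j'g_jb_{i,j}e_j&\text{if }i\notin B,\end{cases}
$$
where $e_j$ are the unit vectors and $\delta_j,\delta'_j$ are selectors of means $\mu$ and $\rho$. Let $E$ be a subspace, and let $K$ be the number of $j$ with $b_{i,j}e_j\notin E$. Up to a null set, the vector in the second line lies in $E$ exactly when $\delta_j'=0$ for all these $j$. This has probability $(1-\rho)^K$. Lemma \ref{lem:halasz}, applied in $\C^n/E$, therefore shows that
$$
\Pv(y\in v+E)\leq\Pv(y'\in E)\qquad\text{for all }v\in\C^n .
$$
We replace the rows one after another, using new independent variables for each. The first replacement turns $D$ into $D_0$ without decreasing the probability. The later ones do not decrease the probability of $D_0$.

\emph{The columns.} Condition on $B$ and on all the selectors. The columns of the new matrix are then independent. The $j$-th column has the form $x+w$, where $x$ has independent Gaussian coordinates on a fixed set $I$ of rows outside $B$, and
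$$
w=\sum_{i\in J}\e_ib_{i,j}e_i
$$
with a fixed set $J\subset B$. Define
$$
w'=\begin{cases}0&\text{if }j\in B',\\[1mm]
\sum_{i\in J}\delta_i'g_ib_{i,j}e_i&\text{if }j\notin B',\end{cases}
$$
with new selectors $\delta'_i$ of mean $\rho$ and new Gaussian variables.

Let $E$ be a subspace. If $e_i\notin E$ for some $i\in I$, then $\Pv(x+w\in E)=0$. Otherwise $x\in E$. In that case let $K$ be the number of $i\in J$ with $b_{i,j}e_i\notin E$. By Lemma \ref{lem:halasz},
$$
\Pv(x+w\in E)\leq\theta+(1-\theta)(1-\rho)^K=\Pv(x+w'\in E).
$$
So we may replace the columns one after another, again without decreasing the probability of $D_0$.

In the resulting matrix the nonzero entries are nonzero multiples of independent Gaussian variables. Given $B$ and $B'$, the edges of $\Gamma$ carry such entries independently. The probability is $\rho$ for $i\notin B$, and it is $\mu\rho$ for $i\in B$, $j\notin B'$. Thus we may assume that the support contains $\Gamma'$. If the support contains a member of $\cM$, then $P$, or an $r\times r$ minor, is a nonzero polynomial in the Gaussian variables. In that case $D_0$ has probability zero.
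\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
Let $X'$ and $X''$ be independent copies of $X$, and put $a_{i,j}=(X'_{i,j}+X''_{i,j})/2$ and $b_{i,j}=(X'_{i,j}-X''_{i,j})/2$. Then $(a_{i,j}+\e_{i,j}b_{i,j})$ has the distribution of $X$. The events $\{b_{i,j}\neq0\}$ are independent and have probabilities
$$
1-\sum_{a\in\C}\Pv(X_{i,j}=a)^2\geq p_{i,j}.
$$
Apply Proposition \ref{prop:signs} conditionally on $X'$ and $X''$, and note that $\mu\rho=\theta^4/256$.
\end{proof}

It remains to compare the removal of $B\times B'$ with independent deletion of edges. In the rest of this section $N$ is larger than a suitable absolute constant, there are at most $N$ rows and at most $N$ columns, and
\begin{equation}\label{eq:param}
\begin{gathered}
s=\lceil\log_2(4N)\rceil,\qquad \lambda=\log_2(8s),\qquad q=s^{-3},\\
\kappa=s^{100},\qquad\theta=\lceil q^{-200\lambda^2}\rceil^{-1}.
\end{gathered}
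\end{equation}

\begin{lem}\label{lem:spread}
Let $\sigma$ be a random matching, independent of $B$, such that
\begin{equation}\label{eq:spread}
\Pv(F\subset\sigma)\leq2\kappa^{-|F|}
\end{equation}
for every set $F$ of edges. With probability at least $1-2^{-s}$ the set $B$ has the following property: for every set $T$ of columns,
$$
\Pv_\sigma\left(\sigma\text{ matches every column of }T\text{ to a row of }B\right)\leq q^{|T|}.
$$
\end{lem}

\begin{proof}
\emph{Step 1: the choice of $B$.} Let $\sigma_1,\sigma_2,\dots$ be independent copies of $\sigma$. For integers $1\leq k\leq4s$ and $u\geq s$, let $\cA_{k,u}$ be the event that the graph $\sigma_1\cup\dots\cup\sigma_k$ has a set $Z$ of at least $u$ vertices such that
\begin{itemize}
\item $Z$ is a disjoint union of connected sets, each with at least $s$ vertices;
\item at least half of the vertices of $Z$ are rows in $B$.
\end{itemize}
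Fix the matchings. Their union has maximal degree at most $k$. For $v\geq s$ it therefore has at most $2N(ek)^v\leq(2ek)^v$ connected sets with $v$ vertices. Summing over the possible sizes of the parts, we find at most $(4ek)^v$ sets of size $v$ with the first property. Each of them has the second property with probability at most $2^v\theta^{v/2}$. Hence
$$
\Pv(\cA_{k,u})\leq\sum_{v\geq u}(8ek\theta^{1/2})^v\leq\theta^{u/4}.
$$
By Markov's inequality and a union bound, with probability at least $1-8s\theta^{s/8}\geq1-2^{-s}$ the set $B$ satisfies
\begin{equation}\label{eq:goodB}
\Pv(\cA_{k,u}\,|\,B)\leq\theta^{u/8}\qquad\text{for all }1\leq k\leq4s,\ u\geq s.
\end{equation}

Fix such a set $B$, and suppose that the assertion fails for a set $T$ with $t\geq1$ columns. Let $\Qv$ be the distribution of $\sigma$ conditioned on matching all of $T$ into $B$. Its density with respect to the distribution of $\sigma$ is at most $q^{-t}$. We shall derive a contradiction to \eqref{eq:goodB}.

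\emph{Step 2: diffuse columns.} Call $j\in T$ \emph{diffuse} if $\Qv(\sigma(j)\in R)\leq\frac14$ for every set $R$ of at most $s$ rows. We claim that at least $t/2$ columns are diffuse.

Suppose not. For each of the other columns choose a set $R_j$ that violates the condition, and let $Y$ count those of these columns with $\sigma(j)\in R_j$. Then $Y\leq t$, and the $\Qv$-expectation of $Y$ exceeds $t/8$. Together with \eqref{eq:spread} this gives
$$
\frac1{16}\leq\Qv\Big(Y\geq\frac t{16}\Big)\leq q^{-t}\,2^{t+1}\Big(\frac s\kappa\Big)^{t/16}\leq2(2s^{-3})^t\leq4s^{-3},
$$
which is false.

\emph{Step 3: growth of components.} Now let $\sigma_1,\sigma_2,\dots$ be independent with distribution $\Qv$. Let $H_k$ be the graph on $T\cup B$ with the edges $(\sigma_l(j),j)$, $j\in T$, $l\leq k$. For $j\in T$ let $\tau_j$ be the first $k$ for which the component of $j$ in $H_k$ has at least $s$ vertices.

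A step $l\leq\tau_j$ is a \emph{success} for $j$ if $\sigma_l(j)$ lies outside the component of $j$ in $H_{l-1}$. Otherwise it is a \emph{failure}. Call $j$ \emph{regular} if, for every $l\leq\tau_j$, at least half of the first $l$ steps are successes. Every success enlarges the component, so a regular column has $\tau_j\leq2s$.

For a diffuse column each step $l\leq\tau_j$ is a success with conditional probability at least $\frac34$. Thus $3^{\text{failures}-\text{successes}}$, stopped at $\tau_j$, is a supermartingale. It reaches the value $3$ with probability at most $\frac13$, so the column is regular with probability at least $\frac23$. By Step 2 the expected number of regular columns is at least $t/3$. Hence there are at least $t/6$ of them with probability at least $\frac16$.

There are at most $\lambda$ powers of two below $4s$. For one of them, $k$, the following event therefore has probability at least $1/(6\lambda)$:
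\begin{equation}\label{eq:class}
\text{at least }\frac t{6\lambda}\text{ regular columns satisfy }\frac k2<\tau_j\leq k .
\end{equation}

Assume \eqref{eq:class}. The columns in question have at least $tk/(24\lambda)$ successes in total. A success of $j$ at step $l$ is an edge of $\sigma_l$ between two different components of $H_{l-1}$. Charge it to the endpoint in the smaller component, breaking ties arbitrarily. That component has fewer than $s$ vertices, and its size at least doubles in step $l$. Since $\sigma_l$ is a matching, a vertex is charged at most once in each step. So it is charged at most $\log_2s+1\leq\lambda$ times altogether.

Let $Z$ be the union of the components of $H_k$ that have at least $s$ vertices. It is not empty, and it contains all the charged vertices. Therefore
$$
|Z|\geq u:=\max\left\{s,\left\lceil\frac{tk}{24\lambda^2}\right\rceil\right\}.
$$
The matching $\sigma_1$ sends the columns of $Z$ to distinct rows of $Z$, so at least half of $Z$ consists of rows in $B$. Thus \eqref{eq:class} implies $\cA_{k,u}$.

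We return to the original distribution of the $k$ matchings and use \eqref{eq:goodB}:
$$
\frac{q^{24\lambda^2u}}{6\lambda}\leq\frac{q^{tk}}{6\lambda}\leq\Pv(\cA_{k,u}\,|\,B)\leq\theta^{u/8}\leq q^{25\lambda^2u}.
$$
This is impossible, because $q^{\lambda^2u}<1/(6\lambda)$.
\end{proof}

We use the theorem of Frankston, Kahn, Narayanan and Park \cite[Theorem 1.1]{FKNP} in the following form. There is an absolute constant $C_0$ such that, if a random subset $S$ of a set with at most $N$ elements satisfies $\Pv(T\subset S)\leq q^{|T|}$ for all $T$, then a set that contains each element independently with probability $\min\{1,C_0q\ln N\}$ includes a possible value of $S$ with probability at least $\frac12$.

\begin{proposition}\label{prop:block}
Let $\Gamma$ be a bipartite graph and $\cM$ a family of matchings. Suppose that, when each edge of $\Gamma$ is kept independently with probability $1/\kappa$, a member of $\cM$ survives with probability at least $\frac12$. Then $\Gamma\setminus(B\times B')$ contains a member of $\cM$ with probability at least $1-2^{1-s}$.
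\end{proposition}

\begin{proof}
Condition the random subgraph on containing a member of $\cM$, and let $\sigma$ be such a member, chosen by a fixed rule. Then $\sigma$ satisfies \eqref{eq:spread}. Fix a set $B$ with the property in Lemma \ref{lem:spread}, and let $S$ be the set of columns that $\sigma$ matches into $B$. Then $\Pv(T\subset S)\leq q^{|T|}$ for all $T$.

We have $sC_0q\ln N\leq\frac12\leq1-\theta$. So the complement of $B'$ can be coupled to contain $s$ independent random sets of density $C_0q\ln N$. By the theorem just quoted, it includes a possible value of $S$ with probability at least $1-2^{-s}$. The corresponding matching belongs to $\cM$, lies in $\Gamma$, and has no edge in $B\times B'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By increasing $C$ we may assume that $N$ is large. Take the parameters \eqref{eq:param}. Since $\ln(1/\theta)=O((\ln s)^3)$, a suitable $C$ gives
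$$
L\geq256\,s\,\kappa\,\theta^{-4}.
$$
Let $\Gamma=G(\theta^4p/256)$, and let $\Gamma_1$ be obtained by keeping each edge of $\Gamma$ with probability $1/\kappa$. The graph $\Gamma_1$ can be coupled to contain $s$ independent copies of $G(p/L)$. So it contains no member of $\cM$ with probability at most $2^{-s}$.

By Markov's inequality, $\Gamma$ satisfies the hypothesis of Proposition \ref{prop:block} with probability at least $1-2^{1-s}$. Hence $G_\theta(p)=\Gamma\setminus(B\times B')$ contains a member of $\cM$ with probability at least $1-2^{2-s}\geq1-1/N$. Theorem \ref{thm:compare} completes the proof.
\end{proof}

\section{The lower estimate}\label{sec:lower}

For a random variable $Y$ with values in the nonnegative integers, let $\med Y$ be the largest $r$ with $\Pv(Y\geq r)\geq\frac12$.

\begin{satz}\label{thm:lower}
Let $A_0$ be a matrix of most likely values of the entries of $X$, and let $D$ and $\cM$ be as in (i), or as in (ii) with $a=0$. Then $X-A_0$ satisfies $D$ with probability at least
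$$
\Pv\left(G(p)\text{ contains no member of }\cM\right).
$$
Consequently, with $L$ as in Theorem \ref{thm:main},
$$
\med\nu\left(G(p/L)\right)\leq\min_{A\in\C^{m\times n}}\med\rank(X-A)\leq\med\nu\left(G(p)\right).
$$
\end{satz}

For matrices of zeros and ones with $\Pv(X_{i,j}=1)\leq\frac12$ one can take $A_0=0$. Thus, for random subgraphs of any bipartite host graph, the thresholds for an invertible biadjacency matrix and for a perfect matching differ by a factor of order at most $L$.

In the following examples $m=n$, and $P$ is the determinant, the permanent, or any polynomial as in (ii) in which all permutations occur. For a set $V$ of rows and a set $U$ of columns we write $w(V,U)=\sum_{i\in V,j\in U}w_{i,j}$.

\begin{bsp}\label{ex:expander}
Let $n\geq2$ and $0<\alpha\leq1$. Suppose that $p_{i,j}\geq w_{i,j}\geq0$, that all row and column sums of $(w_{i,j})$ are at most $d$, and that
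$$
w(V,U)\geq\alpha d\min\{|V|,|U|\}\qquad\text{whenever }|V|+|U|=n+1 .
$$
There are constants $c_1,C_1>0$, depending only on $\alpha$, such that for $d\geq C_1\ln n$
$$
\sup_{a\in\C}\Pv(P(X)=a)\leq e^{-c_1d}.
$$
\end{bsp}

This applies to constant weights, and to weights $\frac12$ on the edges of a regular bipartite graph with a spectral gap. The exponent has the right order. Indeed, if each row consists of $2d$ fair zero-one entries and zeros otherwise, then a given row vanishes with probability $4^{-d}$.

\begin{bsp}\label{ex:band}
There are absolute constants $c_2,C_2>0$ with the following property. Let $n\geq2$, let $d$ be an integer with $C_2\ln n\leq d\leq n$, and suppose that $p_{i,j}\geq\frac12$ whenever $|i-j|<2d$. The other entries are arbitrary. Then
$$
\sup_{a\in\C}\Pv(P(X)=a)\leq e^{-c_2d}.
$$
\end{bsp}

\begin{bsp}\label{ex:regular}
Let $N=n\geq16$, and let the constant in the definition of $L$ be large enough. Suppose that $p_{i,j}\geq\frac12$ on the edges of a $d$-regular bipartite graph $\Gamma$ on all the rows and columns. If $\Gamma$ has edge connectivity at least $L^2$, or if $d\geq L\sqrt n$, then
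$$
\sup_{a\in\C}\Pv(P(X)=a)\leq\frac1n .
$$
\end{bsp}

No expansion is required here. The first condition holds, for instance, for every connected vertex-transitive $\Gamma$ of degree at least $L^2$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The nonzero entries of $X-A_0$ form a graph with the distribution of $G(p)$. If this graph contains no member of $\cM$, then every term of $P$, respectively of every $r\times r$ minor, vanishes. This proves the first assertion and the right-hand inequality. The left-hand inequality is Theorem \ref{thm:main} applied to $X-A$.
\end{proof}

\begin{proof}[Proof of the examples]
By Hall's theorem, a bipartite graph has no perfect matching exactly when there are sets $V,U$ with $|V|+|U|=n+1$ and no edge between them.

For Example \ref{ex:expander} take $\theta=\lceil4/\alpha\rceil^{-1}$. By Chernoff's inequality, outside an event of probability $2ne^{-\alpha d/12}$, every row has weight at most $\alpha d/2$ on $B'$ and every column has weight at most $\alpha d/2$ on $B$. Suppose this holds, and let $|V|+|U|=n+1$ and $k=\min\{|V|,|U|\}$. Then $V\times U$ has weight at least $\alpha dk/2$ outside $B\times B'$. There are at most $2n^{2k}$ such pairs. So $G_\theta(p)$ has no perfect matching with probability at most
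\begin{equation}\label{eq:hall}
2ne^{-\alpha d/12}+2\sum_{k\geq1}n^{2k}e^{-\theta^4\alpha dk/512}\leq e^{-c_1d}.
\end{equation}
Now apply Theorem \ref{thm:compare}.

For Example \ref{ex:band} divide $\{1,\dots,n\}$ into intervals with at least $d$ and fewer than $2d$ elements. On each of the corresponding diagonal blocks, \eqref{eq:hall} applies with $w_{i,j}=\frac12$ and $\alpha=\frac12$. So $G_{1/8}(p)$ has a perfect matching in every block with probability at least $1-ne^{-c_1d/2}$. Again apply Theorem \ref{thm:compare}.

For Example \ref{ex:regular} it is enough, by Theorem \ref{thm:main}, to keep each edge of $\Gamma$ with probability $1/(2L)$ and to find a perfect matching with probability at least $\frac12$. Goel, Kapralov and Khanna \cite{GKK} showed that in every $d$-regular bipartite graph a sampling probability $O(n\ln n/d^2)$ gives a perfect matching with high probability. This settles the case $d\geq L\sqrt n$.

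Now let $\Gamma$ have edge connectivity $\ell\geq L^2$, and let $|V|+|U|=n+1$. By regularity, $V\times U$ contains $d$ more edges than $V^c\times U^c$. So it contains at least half of the edges of the cut between $V\cup U^c$ and $V^c\cup U$. By \cite{KS}, for every integer $k\geq1$ at most $(2n)^{2k}$ cuts of $\Gamma$ have at most $k\ell$ edges. Hence the probability of having no perfect matching is at most
$$
2\sum_{k\geq1}(2n)^{2(k+1)}e^{-k\ell/(4L)}\leq2\sum_{k\geq1}\left((2n)^4e^{-L/4}\right)^k\leq\frac12 .\qedhere
$$
\end{proof}

\end{document}
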